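\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{fullpage}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{fact}{Fact}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{plain}

\newcommand{\R}{\mathbb{R}}
\newcommand{\pmo}{\{-1,1\}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\E}{\mathop{\mathrm{E}}}
\newcommand{\dist}{\mathrm{d}}
\newcommand{\dtv}{\mathrm{d}_{\mathrm{TV}}}
\newcommand{\sign}{\mathrm{sign}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\one}{\mathbf{1}}

\title{A Round--Query Tradeoff for Testing Signed Majorities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

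\begin{abstract}
We determine how the query complexity of testing signed majorities depends on the number of rounds of adaptivity. For every $r \ge 1$, the number of queries needed to test in $r$ rounds whether $f : \{-1,1\}^n \to \{-1,1\}$ is a signed majority is $n^{1/(2r)}$, up to polylogarithmic factors in $n$. The lower bound follows from an invariance principle for \emph{adaptive} algorithms: with fewer queries than this, $r$ rounds are not enough to tell a halfspace with random $\pm 1$ weights from one with Gaussian weights.

These results have three further consequences.
\begin{itemize}
\item A single natural property exhibits a strict adaptivity hierarchy, answering a question of Canonne and Gur. For every constant $r$, round $r+1$ saves a factor polynomial in $n$, and polylogarithmically many queries suffice only with $\Omega(\log n/\log\log n)$ rounds.
\item Testing monotonicity of a halfspace in $r$ rounds requires $n^{1/(2r)}/\mathrm{polylog}(n)$ queries.
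\item Testing in $r$ rounds whether a function is the majority of $k \le n/2$ of its variables requires $k^{1/(2r)}/\mathrm{polylog}(k)$ queries.
\end{itemize}
\end{abstract}

\section{Introduction}

A property tester~\cite{RS96,GGR98} inspects a few values of a function and decides whether the function has a given property or is far from having it. For several basic properties, a tester that chooses its queries in light of earlier answers is exponentially more efficient than one that commits to all of them in advance. The testers that achieve such savings usually perform some form of binary search, so their queries cannot be made in parallel. How much of the saving survives when a tester may pause to look at its answers only a few times?

Canonne and Gur~\cite{CG18} introduced a model for studying this question. The distance between $f,h : \pmo^n \to \pmo$ is $\dist(f,h) := \Pr_x[f(x) \ne h(x)]$ for a uniformly random $x$, and $f$ is \emph{$\epsilon$-far} from a property if its distance to every function with the property exceeds $\epsilon$. An \emph{$\epsilon$-tester} accepts functions with the property and rejects $\epsilon$-far functions, in each case with probability at least $2/3$. An \emph{$r$-round, $q$-query} algorithm makes at most $q$ queries in total, in $r$ batches, where each batch may depend on the answers to the previous ones. So $1$-round algorithms are the non-adaptive ones. (In~\cite{CG18}, an $r$-round algorithm is called $(r-1)$-round-adaptive.) A \emph{halfspace} is a function $\sign(w \cdot x + \theta)$, where $\sign(0) = 1$, and a \emph{signed majority} is a halfspace with $w \in \pmo^n$ and $\theta = 0$.

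Signed majorities are one of the standard examples of the power of adaptivity. Although halfspaces can be tested with $\poly(1/\epsilon)$ queries~\cite{MORS10}, Matulef, O'Donnell, Rubinfeld, and Servedio~\cite{MORS09} showed that this subclass cannot, and they gave a non-adaptive tester for it with $\sqrt{n} \cdot \poly(1/\epsilon)$ queries. Ron and Servedio~\cite{RS15} gave an adaptive tester with $\poly(\log n, 1/\epsilon)$ queries. They also proved that non-adaptive testers need $n^{\Omega(1)}$ queries, and hence that all testers need $\Omega(\log n)$. Their tester uses a logarithmic number of rounds, and Canonne and Gur list it among the results that leave open how much adaptivity is really needed. To our knowledge, even for two rounds the best published bounds are $\Omega(\log n)$ and $O(\sqrt n)$. We close this gap, up to polylogarithmic factors, for every number of rounds.

\subsection{Main result}

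Throughout, $n \ge 2$, $\log$ is the base-$2$ logarithm, and all implicit constants are absolute. In particular, they do not depend on $r$.

\begin{theorem}\label{thm:main}
For every $r \ge 1$ and $\epsilon \in (0,1)$, there is an $r$-round $\epsilon$-tester for signed majorities that makes $n^{1/(2r)} \cdot \poly(\log n, 1/\epsilon)$ queries. Conversely, for all sufficiently large $n$ and every $r \ge 1$, each $r$-round $\frac15$-tester for signed majorities makes $\Omega\big(n^{1/(2r)}/\log^{5/2} n\big)$ queries.
\end{theorem}

So two rounds bring the cost down to about $n^{1/4}$, three rounds to about $n^{1/6}$, and so on. The case $r=1$ shows that the tester of~\cite{MORS09} is nearly optimal among non-adaptive ones. We do not determine the polylogarithmic factors, and so the exact complexity with unlimited adaptivity remains open.

The lower bound is a special case of a statement about algorithms that compare a hidden vector with hyperplanes of their choice.

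\begin{definition}
Let $0 < \kappa \le 1$. A \emph{$\kappa$-dense threshold query} is a pair $(x,\theta) \in [-1,1]^n \times \R$ with $\|x\|_2^2 \ge \kappa n$. Its answer on the hidden vector $w \in \R^n$ is $\sign(w \cdot x + \theta)$.
\end{definition}

We write $\bs$ for a uniformly random vector in $\pmo^n$ and $\bg$ for a vector of $n$ independent standard Gaussians.

\begin{theorem}[Adaptive invariance principle]\label{thm:invariance}
There is a constant $C$ such that every $r$-round, $q$-query algorithm $\calA$ that makes $\kappa$-dense threshold queries satisfies
\[
\big| \Pr[\calA \text{ accepts } \bs] - \Pr[\calA \text{ accepts } \bg] \big|
\le \frac{\log n}{\sqrt n} \left( \frac{C q \log^{3/2} n}{\sqrt\kappa} \right)^{r}.
\]
\end{theorem}

The theorem needs no assumption on how the queries relate to each other: they can be nearly parallel or linearly dependent. Section~\ref{sec:overview} explains the ideas behind both theorems.

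\subsection{Applications}

The adaptivity hierarchy theorems of Canonne and Gur use a different property for each number of rounds. Their first open problem asks whether one property can separate arbitrarily many consecutive levels~\cite{CG18}. Theorem~\ref{thm:main} shows that signed majorities do. Let $Q_r(n)$ be the least number of queries of an $r$-round $\frac15$-tester for signed majorities.

\begin{corollary}\label{cor:hierarchy}
For every constant $r$, we have $Q_r(n)/Q_{r+1}(n) = n^{1/(2r(r+1)) \pm o(1)}$. There is a constant $c > 0$ such that $Q_r(n) \ge Q_{r+1}(n) \log n$ for all large $n$ and all $r \le c\sqrt{\log n/\log\log n}$. Moreover, $Q_r(n)$ is polylogarithmic in $n$ if and only if $r = \Omega(\log n/\log\log n)$.
\end{corollary}

Theorem~\ref{thm:invariance} also applies to other problems about halfspaces. A function is \emph{monotone} if changing an input bit from $-1$ to $1$ never decreases its value. Chen, De, Servedio, and Tan~\cite{CDST15} showed that for every $c>0$ there is an $\epsilon > 0$ such that non-adaptive $\epsilon$-testers for monotonicity of halfspaces need $\Omega(n^{1/2-c})$ queries. In contrast, Chen, Servedio, Tan, and Waingarten~\cite{CSTW17} gave an adaptive tester with $\poly(\log n,1/\epsilon)$ queries that runs in $O(\log n)$ stages. We show that any tester this efficient needs $\Omega(\log n/\log\log n)$ rounds.

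\begin{corollary}\label{cor:monotone}
There is a constant $\epsilon > 0$ such that for all large $n$, every $r$-round $\epsilon$-tester for monotonicity makes $\Omega\big(n^{1/(2r)}/\log^{5/2} n\big)$ queries, even when its input is promised to be a halfspace.
\end{corollary}

Our last application concerns function isomorphism. Blais and O'Donnell~\cite{BO10} proved that $\Omega(k^{1/12})$ non-adaptive queries are needed to test whether a function is the majority of some $k$ of its variables, when $k/n$ is bounded away from $1$. For $k \le n/2$, we raise the exponent to $1/2$ and extend the bound to any number of rounds.

\begin{corollary}\label{cor:majority}
For all large odd $k$ and all $n \ge 2k$, every $r$-round $\frac18$-tester for the property of being the majority of some $k$ of the $n$ variables makes $\Omega\big(k^{1/(2r)}/\log^{5/2} k\big)$ queries.
\end{corollary}

\subsection{Related work}

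\paragraph{Testing classes of halfspaces.}
Our tester builds on three earlier ideas. The criterion that reduces the problem to the magnitudes of the degree-$1$ Fourier coefficients is from~\cite{MORS09}. Estimating the sum of their squares from correlated pairs of points is from~\cite{MORS10}. Passing to a sequence of restrictions, and checking that each is consistent with the one before, is the approach of Ron and Servedio~\cite{RS15}. Our addition is a consistency check that spans a factor of $M^2$ in the number of free variables at a cost linear in $M$, and that can be postponed to the last round.

\paragraph{Invariance principles and lower bounds.}
Multidimensional central limit theorems have been applied to random halfspaces to prove non-adaptive lower bounds in~\cite{BO10,RS15,CST14,CDST15}, and we use hard distributions of the same kind. These proofs fix the matrix of queries before the weights are drawn, as does the invariance principle for functions of halfspaces of Gopalan, O'Donnell, Wu, and Zuckerman~\cite{GOWZ10}. The generic simulation of an adaptive algorithm by a non-adaptive one is exponential in the size of a batch, so such arguments give only logarithmic bounds against two rounds. For a single fixed orthant, much sharper Gaussian approximations are now known~\cite{CCKK26}, but the acceptance region of a tester need not have this form.

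We use Lindeberg's replacement method with a random order of replacement, a device used by Deng and Zhang~\cite{DZ20}. Following the posterior of a vector under noisy linear observations is in the spirit of Eldan's stochastic localization~\cite{Eld13}, and the quantities that control our replacement errors are ridge leverage scores~\cite{AM15}. Price and Woodruff~\cite{PW13} bound the information gained from noisy linear measurements round by round in their work on adaptive sparse recovery.

\subsection{Organization}

Section~\ref{sec:proof} proves Theorems~\ref{thm:main} and~\ref{thm:invariance}, assuming a replacement lemma for noisy linear measurements. Section~\ref{sec:applications} derives the three corollaries, and Section~\ref{sec:replacement} proves the replacement lemma.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

After an overview in Section~\ref{sec:overview}, we give the tester in Section~\ref{sec:upper} and the lower bound in Section~\ref{sec:lower}. We write $\varphi$ and $\Phi$ for the standard Gaussian density and distribution function, and we set $\gamma := \sqrt{2/\pi} = 2\varphi(0)$. We use the standard Fourier notation for Boolean functions~\cite{OD14}, and write $W(h) := \sum_j \widehat{h}(j)^2$ for the weight of $h$ at degree $1$.

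\subsection{Overview of the proof}\label{sec:overview}

\paragraph{The upper bound.}
A function $f$ is close to a signed majority if the average magnitude of its degree-$1$ coefficients is close to $\gamma/\sqrt n$. Estimating one coefficient directly takes about $\sqrt n$ queries. We instead use each round to pass to a nearly balanced restriction with $M^2$ times fewer free variables, where $M \approx n^{1/(2r)}$. When $f$ is a signed majority, about one restriction in $M$ is nearly balanced, and the degree-$1$ coefficients of such a restriction are $M$ times those of its parent. In the last round we verify this relation between consecutive restrictions and estimate one coefficient of the final restriction.

\paragraph{The lower bound.}
Conditioning on the answers to threshold queries gives a distribution on weights that is hard to describe, and adaptive queries can depend on it in arbitrary ways. We therefore replace the tester with a procedure that sees only noisy linear statistics of the hidden vector.

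\begin{definition}
A \emph{measurement} is a triple $(x,\theta,u) \in [-1,1]^n \times \R \times (0,\infty)$. Its \emph{outcome} on $w \in \R^n$ is $w \cdot x + \theta + u\xi$, where $\xi$ is a fresh standard Gaussian, and its \emph{cost} is $1/u$. A \emph{measurement scheme} is a deterministic procedure that makes a bounded number of measurements. Each measurement, and the decision to stop, may depend on all earlier outcomes. The \emph{transcript} $Y_w$ is the sequence of outcomes on $w$, and $B(Y_w)$ is the total cost of the measurements made.
\end{definition}

When $w$ is Gaussian, its posterior given the transcript is also Gaussian, however the measurements were chosen. This lets us prove the following lemma, which puts no limit on adaptivity.

\begin{lemma}[Replacement lemma]\label{lem:replacement}
There is a constant $C_0 \ge 2$ such that the following holds with $\beta := 1/(C_0 \log n)$. Every measurement scheme whose total cost never exceeds $\beta$ satisfies
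\[
\dtv(Y_{\bs}, Y_{\bg}) \le \frac{\E[B(Y_{\bg})]}{\beta}.
\]
\end{lemma}

To answer a threshold query, we measure it with less and less noise until its sign is clear. This costs about $1/|w \cdot x + \theta|$, so the cost is large only for queries that nearly lie on the boundary of the halfspace. After a total cost of $B$ has been spent, every new query still has posterior standard deviation at least about $1/(n^{-1/2} + B)$. Hence a round of $q$ queries multiplies $n^{-1/2} + B$ by about $q$ in expectation, and $r$ rounds cost about $q^r/\sqrt n$.

\subsection{Proof that $n^{1/(2r)}$ queries suffice}\label{sec:upper}

We use the Berry--Esseen theorem, the local limit theorem, and the mean absolute deviation of the binomial distribution, in the following forms~\cite{Pet75,OD14}.

\begin{fact}\label{fact:binomial}
Let $Z_k$ be the sum of $k$ independent uniform signs. Then
\begin{enumerate}
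\item[(a)] $\Pr[Z_k \le z\sqrt k] = \Phi(z) \pm O(1/\sqrt k)$ for every $z \in \R$;
\item[(b)] $\Pr[Z_k = z] = \frac{2}{\sqrt k}\varphi(z/\sqrt k) \pm O(1/k)$ for every integer $z \equiv k \pmod 2$;
\item[(c)] $\E|Z_k| = \gamma\sqrt k \pm O(1)$.
\end{enumerate}
\end{fact}

The next lemma is the criterion of~\cite{MORS09}. We include its short proof.

\begin{lemma}\label{lem:criterion}
If $f : \pmo^n \to \pmo$ and $\eta \ge 0$ satisfy $\frac{1}{\sqrt n}\sum_j |\widehat f(j)| \ge \gamma - \eta$, then $f$ is within distance $O(\sqrt\eta + n^{-1/4})$ of a signed majority.
\end{lemma}

\begin{proof}
Let $\sigma_j = \sign(\widehat f(j))$ and $Z = \sigma \cdot x/\sqrt n$. By Fact~\ref{fact:binomial}(c),
\[
2\E\big[|Z| \cdot \one_{f(x) \ne \sign(Z)}\big] = \E|Z| - \E[f(x) Z] \le \eta + O(n^{-1/2}).
\]
By Fact~\ref{fact:binomial}(a), $\Pr[|Z| \le z] \le z + O(n^{-1/2})$ for every $z > 0$. So the probability that $f(x) \ne \sign(Z)$ is at most $z + O(n^{-1/2}) + (\eta + O(n^{-1/2}))/(2z)$. Take $z = (\eta + n^{-1/2})^{1/2}$.
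\end{proof}

\begin{lemma}\label{lem:upper}
For every $r \ge 1$ and $\epsilon \in (0,1)$, signed majorities have an $r$-round $\epsilon$-tester that makes $n^{1/(2r)} \cdot \poly(\log n,1/\epsilon)$ queries.
\end{lemma}

\begin{proof}
Let $A \ge 2$ be a constant that we fix in the completeness analysis, and let $\delta = c\epsilon^4/\log^2 n$, where $c > 0$ is sufficiently small in terms of $A$. If $n < \delta^{-2}$, we query $O(n/\epsilon)$ random points and accept if some signed majority agrees with all the answers. A union bound over the $2^n$ signed majorities shows that this is a valid tester. So assume that $n \ge \delta^{-2}$.

Let $m = \lceil \max\{n^{1/r}, \delta^{-2}\} \rceil$, and let $d$ be the largest integer with $m^{d-1} \le \delta^2 n$. Then $1 \le d \le \min\{r,\log n\}$. Set $k_0 = n$, and for $1 \le t \le d$ set $k_t = m^{d-t}$ and $M_t = \sqrt{k_{t-1}/k_t}$. These choices give
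\begin{equation}\label{eq:parameters}
k_d = 1, \qquad k_t \ge \delta^{-2} \ \text{ for } t < d, \qquad 1/\delta \le M_t \le \sqrt m/\delta .
\end{equation}

\medskip\noindent\emph{The chain.}
A \emph{run} of the tester builds sets $[n] = K_0 \supset K_1 \supset \cdots \supset K_d = \{i\}$, where $K_t$ is a uniformly random subset of $K_{t-1}$ of size $k_t$. It also builds functions $f_t$ on $\pmo^{K_t}$, starting with $f_0 = f$.

In round $t$, for $1 \le t < d$, the run draws $\lceil M_t/\delta^2 \rceil$ independent random assignments to the variables in $K_{t-1} \setminus K_t$. Each one defines a restriction of $f_{t-1}$. The run estimates the means of all these restrictions to within $\delta$, with total failure probability at most $\delta^3$. It lets $f_t$ be the restriction whose estimated mean is smallest in absolute value.

For the analysis, we end the chain with the real-valued function $f_d(y) = \gamma \cdot \sign(\widehat{f_{d-1}}(i)) \cdot y_i$. Let $\calH_t$ denote the history $(K_1,f_1,\ldots,K_t,f_t)$.

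For $1 \le t \le d$, let $x \in \pmo^{K_{t-1} \setminus K_t}$ and $y \in \pmo^{K_t}$ be uniformly random, and define
\[
p_t = \Pr[f_{t-1}(x,y) \ne f_{t-1}(x,-y)], \qquad
C_t = M_t \cdot \E\left[\frac{f_{t-1}(x,y) - f_{t-1}(x,-y)}{2} \cdot f_t(y)\right].
\]
Expanding in the Fourier basis gives $C_t = M_t \sum_T \widehat{f_{t-1}}(T) \widehat{f_t}(T)$, where the sum is over the sets $T \subseteq K_t$ of odd size. Since $\|f_t\|_2 \le 1$, the Cauchy--Schwarz inequality yields
\begin{equation}\label{eq:degree-one}
\Big| C_t - M_t \sum_{j \in K_t} \widehat{f_{t-1}}(j)\widehat{f_t}(j) \Big| \le e_t,
\qquad \text{where } e_t := M_t \Big( \sum_{T \subseteq K_t,\ |T| \ge 3} \widehat{f_{t-1}}(T)^2 \Big)^{1/2}.
\end{equation}
A fixed set of size at least $3$ lies inside $K_t$ with probability at most $(k_t/k_{t-1})^3 = M_t^{-6}$. So by the Jensen inequality and Parseval's identity,
\begin{equation}\label{eq:high-degree}
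\E[e_t \mid \calH_{t-1}] \le M_t^{-2} \le \delta^2 .
\end{equation}

\medskip\noindent\emph{The checks.}
In round $d$, the run computes the following estimates from fresh samples.
\begin{itemize}
\item For $0 \le t < d$, it computes an estimate $\widetilde W_t$ of $W(f_t)$. If $y$ and $y'$ are uniform and $\delta$-correlated, then
\[
\frac1\delta \E\left[\frac{f_t(y) - f_t(-y)}{2} \cdot f_t(y')\right] = \sum_{|T| \text{ odd}} \delta^{|T|-1} \widehat{f_t}(T)^2 \in [W(f_t),\, W(f_t) + \delta^2].
\]
So $\poly(1/\delta)$ samples give $|\widetilde W_t - W(f_t)| \le 2\delta$, except with probability $\delta^3$.
\item For $1 \le t \le d$, it computes the empirical averages $\widetilde p_t$ and $\widetilde C_t$ that correspond to $p_t$ and $C_t$, using $\lceil M_t/\delta^5 \rceil$ samples $(x,y)$. For $t = d$, it uses $\gamma y_i$ in place of $f_d(y)$ and takes the absolute value of the average, which is legitimate because $C_d = \gamma M_d |\widehat{f_{d-1}}(i)|$.
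\end{itemize}
The run \emph{passes} if for all $t$,
\[
\widetilde W_t \le \gamma^2 + A\delta, \qquad \widetilde p_t \le 2A/M_t, \qquad \widetilde C_t \ge \gamma^2 - A\delta .
\]
The tester performs $\lceil 2/\delta \rceil$ independent runs in parallel and accepts if they all pass. It uses $d \le r$ rounds, and by~\eqref{eq:parameters} it makes $n^{1/(2r)} \cdot \poly(\log n, 1/\epsilon)$ queries.

A single sample for $\widetilde C_t$ has second moment at most $M_t^2 p_t$, and a single sample for $\widetilde p_t$ has second moment $p_t$. By Chebyshev's inequality, the following statements hold for a given $t$ except with probability $O(A\delta^3)$:
\begin{itemize}
\item if $p_t \le A/M_t$, then $\widetilde p_t \le 2A/M_t$;
\item if $p_t > 4A/M_t$, then $\widetilde p_t > 2A/M_t$;
\item if $p_t \le 4A/M_t$, then $|\widetilde C_t - C_t| \le \delta$.
\end{itemize}
Call a run \emph{accurate} if these statements hold for every $t$, and all its estimates of means and of the $W(f_t)$ are within their stated errors. The probability that some run is not accurate is $O(Ad\delta^2) \le 1/100$.

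\medskip\noindent\emph{Completeness.}
Let $f(x) = \sign(\sigma \cdot x)$ with $\sigma \in \pmo^n$. For $t < d$, we have $f_t(y) = \sign(a_t + \sum_{j \in K_t} \sigma_j y_j)$ for some integer $a_t$, and $a_0 = 0$.

Suppose that $1 \le t < d$ and $|a_{t-1}| \le \sqrt{k_{t-1}}$. A random assignment produces the offset $a_{t-1} + Z_{k_{t-1} - k_t}$, and $k_{t-1} - k_t \ge k_{t-1}/2$. Since $\delta\sqrt{k_t} \ge 1$, the interval $[-\delta\sqrt{k_t}, \delta\sqrt{k_t}]$ contains at least $\delta\sqrt{k_t}/2$ integers of the right parity. By Fact~\ref{fact:binomial}(b), the offset equals each of them with probability $\Omega(1/\sqrt{k_{t-1}})$. So it falls in this interval with probability $\Omega(\delta/M_t)$, and one of the assignments drawn in round $t$ does so except with probability $e^{-\Omega(1/\delta)} \le \delta^3$.

By Fact~\ref{fact:binomial}(a), the corresponding restriction has mean $\pm O(\delta)$. If the run is accurate, then $f_t$ also has mean $\pm O(\delta)$. Applying Fact~\ref{fact:binomial}(a) again gives $|a_t| = O(\delta)\sqrt{k_t} \le \sqrt{k_t}$, with an implicit constant that does not depend on $t$. By induction and a union bound, with probability at least $9/10$ all runs are accurate and satisfy $|a_t| = O(\delta)\sqrt{k_t}$ for all $t < d$. Assume that this is the case.

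For $t < d$ and $j \in K_t$, Fact~\ref{fact:binomial}(b) gives
\[
\sigma_j \widehat{f_t}(j) = \Pr\big[a_t + Z_{k_t - 1} \in \{-1,0\}\big] = \frac{\gamma \pm O(\delta)}{\sqrt{k_t}},
\]
and we also have $\sigma_i \widehat{f_d}(i) = \gamma$. Hence $W(f_t) = \gamma^2 \pm O(\delta)$, and the sum in~\eqref{eq:degree-one}, multiplied by $M_t$, equals $\gamma^2 \pm O(\delta)$. Since $|\widehat{f_{t-1}}(T)|$ depends only on $|T|$, the value of $e_t$ is the same for every choice of $K_t$. So $e_t \le \delta^2$ by~\eqref{eq:high-degree}, and $C_t = \gamma^2 \pm O(\delta)$.

Finally, $f_{t-1}(x,y) \ne f_{t-1}(x,-y)$ is possible only if $|a_{t-1} + \sum_j \sigma_j x_j| \le |\sum_j \sigma_j y_j|$. By Fact~\ref{fact:binomial}(b), this has probability $O(\E[|Z_{k_t}| + 1]/\sqrt{k_{t-1}}) = O(1/M_t)$.

The implicit constants in these three estimates do not depend on $A$. We can therefore fix $A$ so that $W(f_t) \le \gamma^2 + (A-2)\delta$, $C_t \ge \gamma^2 - (A-1)\delta$, and $p_t \le A/M_t$. Then every run passes.

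\medskip\noindent\emph{Soundness.}
Let $f$ be any function that is accepted with probability greater than $1/3$. For a single run, let $G_t$ be the event that
\[
W(f_\ell) \le \gamma^2 + 2A\delta \ \text{ for } 0 \le \ell \le t
\qquad \text{and} \qquad
C_\ell \ge \gamma^2 - 2A\delta \ \text{ for } 1 \le \ell \le t .
\]
This event is determined by $\calH_t$, and $G_t \subseteq G_{t-1}$. Since $W(f_d) = \gamma^2$, every accurate run that passes satisfies $G_d$. If $\Pr[G_d] < 1 - \delta$, then $f$ is accepted with probability at most $(1-\delta)^{2/\delta} + 1/100 < 1/3$. Hence $\Pr[G_d] \ge 1 - \delta$.

Define $v_t = \sqrt{k_t}\,\widehat{f_t}(i)$, where $K_d = \{i\}$. Given $\calH_t$, the index $i$ is uniform in $K_t$. So by~\eqref{eq:degree-one},
\[
\E[v_t^2 \mid \calH_t] = W(f_t)
\qquad \text{and} \qquad
\E[v_{t-1}v_t \mid \calH_t] = M_t \sum_{j \in K_t} \widehat{f_{t-1}}(j)\widehat{f_t}(j) \ge C_t - e_t .
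\]
Together with~\eqref{eq:high-degree}, these give
\begin{align*}
\E\big[\one_{G_t}(v_{t-1} - v_t)^2\big]
&\le \E\big[\one_{G_{t-1}} v_{t-1}^2\big] + \E\big[\one_{G_t} v_t^2\big] - 2\E\big[\one_{G_t} v_{t-1}v_t\big] \\
&\le 2(\gamma^2 + 2A\delta) - 2(1-\delta)(\gamma^2 - 2A\delta) + 2\delta^2 = O(\delta).
\end{align*}
By the triangle and Cauchy--Schwarz inequalities, $\E[\one_{G_d}|v_0 - v_d|] = O(d\sqrt\delta)$. Since $|v_d| = \gamma$, we conclude that
\[
\frac{1}{\sqrt n}\sum_j |\widehat f(j)| = \E|v_0| \ge (1-\delta)\gamma - O(d\sqrt\delta).
\]
By Lemma~\ref{lem:criterion}, $f$ is within distance $O(\sqrt d\,\delta^{1/4} + n^{-1/4})$ of a signed majority. Since $d \le \log n$ and $n \ge \delta^{-2}$, this distance is at most $\epsilon$ when $c$ is small enough.
\end{proof}

\subsection{Proof that $n^{1/(2r)}$ queries are necessary}\label{sec:lower}

We first describe the posterior distribution under a measurement scheme. A transcript determines the measurements $(x^{(j)},\theta_j,u_j)$ that produced it, and hence the matrix
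\[
\Lambda := \sum_j \frac{x^{(j)} (x^{(j)})^\top}{u_j^2}.
\]
For $S \subseteq [n]$, let $\Lambda_S$ be the principal submatrix of $\Lambda$ indexed by $S$.

\begin{lemma}\label{lem:posterior}
Run a measurement scheme on a vector $w$ whose coordinates in $S$ are independent standard Gaussians and whose other coordinates are fixed. Given the transcript, $w_S$ is Gaussian with covariance $(I + \Lambda_S)^{-1}$.
\end{lemma}

\begin{proof}
Given $w$, the density of the transcript at $(y_1,\ldots,y_N)$ is
\[
\prod_{j \le N} \frac{1}{u_j}\,\varphi\left(\frac{y_j - \theta_j - w \cdot x^{(j)}}{u_j}\right).
\]
Here $N$ and the measurements are functions of the outcomes and do not otherwise depend on $w$. Multiplying by the prior density gives the exponential of a quadratic polynomial in $w_S$ whose quadratic part is $-\frac12 w_S^\top (I + \Lambda_S) w_S$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:invariance}]
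By averaging over its random choices, we may assume that $\calA$ is deterministic and that $q \ge 1$. Let $\beta \le 1/2$ be as in Lemma~\ref{lem:replacement}, and let $\tau = 2\sqrt{\ln n}$.

We simulate $\calA$ with a measurement scheme that handles the queries one at a time. To answer $(x,\theta)$, the scheme makes the measurements $(x,\theta,u)$ for $u = n, n/2, n/4, \ldots$ until an outcome $y$ satisfies $|y| > \tau u$. It then gives $\calA$ the answer $\sign(y)$. If a measurement would raise the total cost above $\beta$, the scheme does not make it and \emph{aborts}. It accepts if it does not abort and $\calA$ accepts.

Every measurement made has $u \ge 2$, so there are at most $q\log n$ of them. Except with probability $2q\log n/n^2$, all their noise variables satisfy $|\xi| \le \tau$. In that case every answer given to $\calA$ is correct. So for every $w$,
\begin{equation}\label{eq:simulation}
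\big|\Pr[\calA \text{ accepts } w] - \Pr[\text{the scheme accepts } w]\big| \le \Pr[\text{the scheme aborts on } w] + \frac{2q\log n}{n^2}.
\end{equation}

We now bound the cost when the hidden vector is $\bg$. Call a measurement \emph{attempted} if it is made or if it causes the abort. Let $b_t$ be $n^{-1/2}$ plus the total cost of the measurements attempted while simulating the first $t$ rounds. If the scheme has aborted before round $t$, then $b_t = b_{t-1}$.

Otherwise, condition on the transcript of the first $t-1$ rounds, which fixes the queries of round $t$. The matrix $\Lambda$ of this transcript satisfies
\[
1 + \|\Lambda\| \le 1 + \tr(\Lambda) \le 1 + n\Big(\sum_j 1/u_j\Big)^2 \le n b_{t-1}^2 .
\]
Let $(x,\theta)$ be a query of round $t$, and let $v = \bg \cdot x + \theta$. By Lemma~\ref{lem:posterior}, $v$ is Gaussian with variance $x^\top(I+\Lambda)^{-1}x \ge \kappa/b_{t-1}^2$. In particular, its density is at most $b_{t-1}/\sqrt\kappa$ everywhere.

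Draw in advance an independent noise variable $\xi_u$ for each noise level $u$ of this query. The measurement at a level $u < n$ is attempted only if the measurement at level $2u$ was made and was inconclusive. This requires $u \ge 1$ and $|v + 2u\xi_{2u}| \le 2\tau u$. The latter event has probability at most $4\tau u \, b_{t-1}/\sqrt\kappa$, so level $u$ contributes at most $4\tau b_{t-1}/\sqrt\kappa$ to the expected cost. There are at most $\log n$ levels with $1 \le u < n$, and level $n$ costs $1/n \le b_{t-1}$. Summing over the queries of the round, the conditional expectation of $b_t$ is at most
\[
b_{t-1}\left(1 + q + \frac{4\tau q \log n}{\sqrt\kappa}\right) \le \Gamma b_{t-1},
\qquad \text{where } \Gamma = O\left(\frac{q\log^{3/2} n}{\sqrt\kappa}\right).
\]
Therefore $\E[b_r] \le \Gamma^r/\sqrt n$. Set $\eta = \Gamma^r/(\beta\sqrt n)$.

The scheme aborts only if $b_r > \beta$, so by Markov's inequality it aborts on $\bg$ with probability at most $\eta$. Its total cost never exceeds $\beta$ and is at most $b_r$, so Lemma~\ref{lem:replacement} gives $\dtv(Y_{\bs},Y_{\bg}) \le \eta$. Whether the scheme accepts or aborts is determined by the transcript. Hence it aborts on $\bs$ with probability at most $2\eta$, and its acceptance probabilities on $\bs$ and $\bg$ differ by at most $\eta$. By~\eqref{eq:simulation},
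\[
\big|\Pr[\calA \text{ accepts } \bs] - \Pr[\calA \text{ accepts } \bg]\big| \le 4\eta + \frac{4q\log n}{n^2}.
\]
Since $1/\beta = C_0 \log n$ and $r \ge 1$, this is at most the claimed bound when $C$ is large enough.
\end{proof}

It remains to show that a halfspace with Gaussian weights is far from every signed majority. The following standard fact is a consequence of the two-dimensional central limit theorem and the corresponding identities for a pair of Gaussians; see~\cite[Chapter 5]{OD14}. In the second identity, convergence of the expectation follows from $\E[(b \cdot x)^2] = 1$.

\begin{fact}\label{fact:angle}
Let $a, b \in \R^n$ be unit vectors whose entries have magnitude at most $\eta$, and let $x \in \pmo^n$ be uniform. Then
\[
\Pr[\sign(a \cdot x) \ne \sign(b \cdot x)] = \frac{\arccos(a \cdot b)}{\pi} \pm o(1)
\quad \text{and} \quad
\E[\sign(a \cdot x)\,(b \cdot x)] = \gamma\,(a \cdot b) \pm o(1),
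\]
where the error terms tend to $0$ as $\eta \to 0$, uniformly in $n$, $a$, and $b$.
\end{fact}

\begin{lemma}\label{lem:lower}
For all sufficiently large $n$, every $r$-round $\frac15$-tester for signed majorities makes $\Omega\big(n^{1/(2r)}/\log^{5/2} n\big)$ queries.
\end{lemma}

\begin{proof}
Let $a = \bg/\|\bg\|_2$. With probability $1 - o(1)$, we have $\|a\|_\infty = o(1)$ and, by the law of large numbers, $\|a\|_1/\sqrt n = \gamma \pm o(1)$. In that case $a \cdot \sigma/\sqrt n \le \gamma + o(1)$ for every $\sigma \in \pmo^n$. Since $\gamma < 0.8 < \cos(\pi/5)$, Fact~\ref{fact:angle} shows that $\sign(\bg \cdot x)$ is then $\frac15$-far from being a signed majority.

A tester therefore accepts $\sign(\bg \cdot x)$ with probability at most $1/3 + o(1)$, and it accepts $\sign(\bs \cdot x)$ with probability at least $2/3$. Its queries are $1$-dense threshold queries. By Theorem~\ref{thm:invariance}, its number of queries $q$ satisfies
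\[
\frac{\log n}{\sqrt n}\,\big(Cq\log^{3/2} n\big)^r \ge \frac14,
\qquad \text{and so} \qquad
q \ge \frac{n^{1/(2r)}}{4C\log^{5/2} n}. \qedhere
\]
\end{proof}

Lemmas~\ref{lem:upper} and~\ref{lem:lower} together give Theorem~\ref{thm:main}.

\section{Applications}\label{sec:applications}

\subsection{An adaptivity hierarchy}

The first corollary only requires comparing the two bounds in Theorem~\ref{thm:main}.

\newtheorem*{hiercor}{Corollary~\ref{cor:hierarchy}}
\begin{hiercor}[Restated]
For every constant $r$, we have $Q_r(n)/Q_{r+1}(n) = n^{1/(2r(r+1)) \pm o(1)}$. There is a constant $c > 0$ such that $Q_r(n) \ge Q_{r+1}(n) \log n$ for all large $n$ and all $r \le c\sqrt{\log n/\log\log n}$. Moreover, $Q_r(n)$ is polylogarithmic in $n$ if and only if $r = \Omega(\log n/\log\log n)$.
\end{hiercor}

\begin{proof}
By Theorem~\ref{thm:main}, there is a constant $a$ such that for all large $n$ and all $r$, the value $Q_r(n)$ is within a factor $\log^a n$ of $n^{1/(2r)}$. So $Q_r(n)/Q_{r+1}(n)$ is within a factor $\log^{2a} n$ of $n^{1/(2r(r+1))}$. This proves the first claim. The ratio is at least $\log n$ whenever $2r(r+1) \le \log n/((2a+1)\log\log n)$, which proves the second. The third holds because $n^{1/(2r)}$ is polylogarithmic exactly when $r = \Omega(\log n/\log\log n)$.
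\end{proof}

\subsection{Monotonicity of halfspaces}

Theorem~\ref{thm:invariance} allows arbitrary thresholds, so it continues to apply after we shift all the weights by a constant.

\newtheorem*{monocor}{Corollary~\ref{cor:monotone}}
\begin{monocor}[Restated]
There is a constant $\epsilon > 0$ such that for all large $n$, every $r$-round $\epsilon$-tester for monotonicity makes $\Omega\big(n^{1/(2r)}/\log^{5/2} n\big)$ queries, even when its input is promised to be a halfspace.
\end{monocor}

\begin{proof}
For $w \in \R^n$, let $f_w(x) = \sign(\sum_j (1 + w_j)x_j)$. A query to $f_w$ at $x$ is the $1$-dense threshold query $(x, \sum_j x_j)$. The function $f_{\bs}$ has non-negative weights, so it is always monotone.

Let $a$ be the unit vector proportional to $(1 + \bg_j)_{j \le n}$. Let $N = \{j : 1 + \bg_j < 0\}$, and let $b = \one_N/\sqrt{|N|}$. With probability $1 - o(1)$, the entries of $a$ and $b$ have magnitude $o(1)$ and, by the law of large numbers, $a \cdot b = -\lambda \pm o(1)$, where
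\[
\lambda = \frac{\E[\max\{0, -1-\bg_1\}]}{\sqrt{2\Pr[\bg_1 < -1]}} > 0 .
\]
Fact~\ref{fact:angle} then gives $\E[f_{\bg}(x)(b \cdot x)] = -\gamma\lambda \pm o(1)$. A monotone function $h$ has non-negative degree-$1$ coefficients, so $\E[h(x)(b \cdot x)] \ge 0$. By the Cauchy--Schwarz inequality,
\[
2\sqrt{\dist(f_{\bg},h)} = \|h - f_{\bg}\|_2 \ge \gamma\lambda - o(1).
\]
So with probability $1 - o(1)$, the halfspace $f_{\bg}$ is $\epsilon$-far from monotone for $\epsilon = \gamma^2\lambda^2/5$. The bound now follows from Theorem~\ref{thm:invariance} as in the proof of Lemma~\ref{lem:lower}.
\end{proof}

\subsection{Isomorphism to majority}

Here the number of relevant variables must be exactly $k$. We arrange this by pairing up $2k$ variables and letting each hidden sign select one variable from its pair.

\newtheorem*{majcor}{Corollary~\ref{cor:majority}}
\begin{majcor}[Restated]
For all large odd $k$ and all $n \ge 2k$, every $r$-round $\frac18$-tester for the property of being the majority of some $k$ of the $n$ variables makes $\Omega\big(k^{1/(2r)}/\log^{5/2} k\big)$ queries.
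\end{majcor}

\begin{proof}
In this proof $\bs$ and $\bg$ have dimension $k$, and asymptotics are as $k \to \infty$. Let $\Pi$ be a uniformly random partition of $[2k]$ into ordered pairs $(i_1,j_1),\ldots,(i_k,j_k)$. For $w \in \R^k$, define
\[
f_{\Pi,w}(x) = \sign\Big(\sum_{\ell \le k} \Big(\tfrac{1 + w_\ell}{2}\,x_{i_\ell} + \tfrac{1 - w_\ell}{2}\,x_{j_\ell}\Big)\Big) = \sign\big(w \cdot x^\Pi + \theta(x)\big),
\]
where $x^\Pi_\ell = (x_{i_\ell} - x_{j_\ell})/2$ and $\theta(x) = \frac12\sum_{j \le 2k} x_j$. The function $f_{\Pi,\bs}$ is always the majority of $k$ variables.

With probability $1 - o(1)$, the weight vector of $f_{\Pi,\bg}$ has squared norm $(1 \pm o(1))k$ and entries of magnitude $o(\sqrt k)$, and its $k$ largest entries sum to $\sum_\ell (1 + |\bg_\ell|)/2 = (\frac{1+\gamma}{2} \pm o(1))k$. Since $\frac{1+\gamma}{2} < 0.9 < \cos(\pi/8)$, Fact~\ref{fact:angle} shows that $f_{\Pi,\bg}$ is then $\frac18$-far from the property. By averaging, a tester yields a deterministic $r$-round, $q$-query algorithm whose acceptance probabilities on $f_{\Pi,\bs}$ and $f_{\Pi,\bg}$ differ by at least $1/3 - o(1)$. We may assume that $q \le \sqrt k$. Over all sequences of answers, this algorithm queries at most $2^q$ different points.

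Fix one of these points $x$, and let $z \le k$ be the number of occurrences of the less frequent value among $x_1,\ldots,x_{2k}$. The number of non-zero entries of $x^\Pi$ is $\|x^\Pi\|_2^2 \le z$.
\begin{itemize}
\item Suppose that $z < k/4$. Then $|\theta(x)| > 3k/4$. So $f_{\Pi,\bs}(x) = \sign(\theta(x))$ always, and $f_{\Pi,\bg}(x) = \sign(\theta(x))$ except with probability $e^{-\Omega(k)}$.
\item Suppose that $z \ge k/4$. Then $\E\|x^\Pi\|_2^2 = z(2k-z)/(2k-1) \ge k/8$. Exchanging two elements in $\Pi$ changes $\|x^\Pi\|_2^2$ by at most $2$. By the bounded differences inequality for random permutations~\cite{McD89}, $\|x^\Pi\|_2^2 \ge k/16$ except with probability $e^{-\Omega(k)}$.
\end{itemize}
By a union bound, these exceptional events have total probability $2^q e^{-\Omega(k)} = o(1)$. Answer every query of the first kind with $\sign(\theta(x))$, and fix any $\Pi$ for which all queries of the second kind satisfy $\|x^\Pi\|_2^2 \ge k/16$. The result is an $r$-round algorithm that makes at most $q$ threshold queries in dimension $k$, all of them $\frac1{16}$-dense. Applying Theorem~\ref{thm:invariance} and averaging over $\Pi$ gives
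\[
\frac13 - o(1) \le \frac{\log k}{\sqrt k}\,\big(4Cq\log^{3/2} k\big)^r,
\]
and the bound on $q$ follows.
\end{proof}

\section{Proof of the replacement lemma}\label{sec:replacement}

\subsection{Posterior variances}

Fix a measurement scheme whose total cost never exceeds $\beta \le 1/2$. For $S \subseteq [n]$, let $P_S$ be the distribution of its transcript when the coordinates of $w$ are independent, those in $S$ are standard Gaussians, and the others are uniform signs. We write $\E_S$ for expectations in this experiment. By Lemma~\ref{lem:posterior}, given the transcript and the coordinates outside $S$, each $w_i$ with $i \in S$ is Gaussian with some mean $\mu_i$ and with variance $1 - \ell_i$, where
\[
\ell_i := \big[I - (I + \Lambda_S)^{-1}\big]_{ii} = \big[\Lambda_S (I + \Lambda_S)^{-1}\big]_{ii} \ge 0 .
\]
The number $\ell_i$ measures how much the scheme has learned about $w_i$. A cheap transcript cannot reveal much about many coordinates.

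\begin{lemma}\label{lem:leverage}
For every $S$ and every transcript of cost $B$, we have $\ell_i \le B$ for all $i \in S$, and $\sum_{i \in S} \ell_i^2 \le 2B^2\log n$.
\end{lemma}

\begin{proof}
Let $a_j \in \R^S$ be the restriction of $x^{(j)}/u_j$ to $S$, so that $\Lambda_S = \sum_j a_j a_j^\top$. Since $I \preceq I + \Lambda_S$ and $a_j a_j^\top \preceq I + \Lambda_S$, we have
\[
\|(I + \Lambda_S)^{-1}a_j\|_2^2 \le a_j^\top (I + \Lambda_S)^{-1} a_j \le 1 .
\]
Let $K \subseteq S$, and let $D_K$ be the projection onto the coordinates in $K$. The entries of $a_j$ have magnitude at most $1/u_j$, so
\[
\sum_{i \in K} \ell_i = \sum_j a_j^\top (I + \Lambda_S)^{-1} D_K a_j \le \sum_j \|D_K a_j\|_2 \le \sum_j \frac{\sqrt{|K|}}{u_j} = B\sqrt{|K|}.
\]
Taking $K$ to index the $k$ largest of the $\ell_i$ shows that the $k$th largest is at most $B/\sqrt k$. Both claims follow, since $\sum_{k \le n} 1/k \le 2\log n$.
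\end{proof}

Next we bound the effect of replacing one Gaussian with a sign. The bound is quadratic in $\ell_i$ because the two distributions have the same first three moments.

\begin{lemma}\label{lem:one-step}
There is a constant $C_1$ such that $\dtv(P_S, P_{S \setminus \{i\}}) \le C_1 \E_S[\ell_i^2]$ for every $S$ and every $i \in S$.
\end{lemma}

\begin{proof}
Write $\mu = \mu_i$ and $\ell = \ell_i$. By Lemma~\ref{lem:leverage}, $\ell \le 1/2$. Fix the coordinates outside $S$. Let $\rho_z(y)$ be the density of the transcript $y$ when $w_i = z$ and the other coordinates in $S$ are Gaussian, and let $\rho(y) = \int \rho_z(y)\varphi(z)\,dz$. By Bayes' rule, the posterior density of $w_i$ at $z$ is $\rho_z(y)\varphi(z)/\rho(y)$. This is continuous in $z$, so it equals the density of the Gaussian with mean $\mu$ and variance $1-\ell$ at every $z$. Evaluating at $z = \pm1$ gives
\[
\frac{\rho_1(y) + \rho_{-1}(y)}{2\rho(y)} = L(\mu,\ell) := \frac{1}{\sqrt{1-\ell}}\exp\left(-\frac{\ell + \mu^2}{2(1-\ell)}\right)\cosh\left(\frac{\mu}{1-\ell}\right).
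\]
The left-hand side is the likelihood ratio between the transcript when $w_i$ is a uniform sign and the transcript when it is Gaussian. Averaging over the coordinates outside $S$, we obtain
\begin{equation}\label{eq:ratio}
\dtv(P_S, P_{S \setminus \{i\}}) \le \tfrac12 \E\nolimits_S \big|L(\mu,\ell) - 1\big| .
\end{equation}

For $|\mu| \le 1$, the logarithms of the three factors of $L$ are
\[
\frac{\ell}{2} \pm O(\ell^2), \qquad -\frac{\ell + \mu^2}{2} \pm O(\ell^2 + \ell\mu^2), \qquad \frac{\mu^2}{2} \pm O(\ell\mu^2 + \mu^4).
\]
The main terms cancel, so $|L - 1| = O(\ell^2 + \mu^4)$. The same bound holds for $|\mu| > 1$, because the posterior density is at most $1/\sqrt{2\pi(1-\ell)}$ and therefore $0 \le L \le \sqrt{2e}$.

It remains to bound $\E_S[\mu^4]$, which is finite by Jensen's inequality. The polynomial $w_i^4 - 6w_i^2 + 3$ has expectation $0$ under the prior. Under the posterior, its expectation is
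\[
\mu^4 + 6\mu^2(1-\ell) + 3(1-\ell)^2 - 6(\mu^2 + 1 - \ell) + 3 = \mu^4 - 6\mu^2\ell + 3\ell^2 .
\]
Hence $\E_S[\mu^4] \le 6\E_S[\mu^2\ell] \le 6\sqrt{\E_S[\mu^4]\E_S[\ell^2]}$, which gives $\E_S[\mu^4] \le 36\E_S[\ell^2]$. The lemma now follows from~\eqref{eq:ratio}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:replacement}}

Take $C_0 = \max\{2,\sqrt{8C_1}\}$, so that $4C_1\log^2 n \le 1/(2\beta^2)$. For $0 \le k \le n$, let $\overline P_k$ be the average of $P_S$ over all sets $S$ of size $k$. Then $\overline P_0$ is the distribution of $Y_{\bs}$, and $\overline P_n$ is the distribution of $Y_{\bg}$.

Removing a random element from a random set of size $k$ leaves a random set of size $k-1$. So by Lemmas~\ref{lem:one-step} and~\ref{lem:leverage}, with $S$ uniform among the sets of size $k \ge 1$,
\[
\dtv(\overline P_k, \overline P_{k-1})
\le \E_{S}\left[\frac1k \sum_{i \in S} \dtv(P_S, P_{S \setminus \{i\}})\right]
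\le \frac{2C_1\log n}{k} \E_{Y \sim \overline P_k}\big[B(Y)^2\big].
\]

The right-hand side involves the cost under $\overline P_k$, whereas the lemma refers only to the cost under $\overline P_n$. To relate the two, let $\Delta = \max_k \dtv(\overline P_k, \overline P_n)$. The cost is a function of the transcript with values in $[0,\beta]$, so
\[
\E_{Y \sim \overline P_k}\big[B(Y)^2\big] \le \E\big[B(Y_{\bg})^2\big] + \beta^2\Delta \le \beta\E[B(Y_{\bg})] + \beta^2\Delta .
\]
Summing over $k$ and using $\sum_{k \le n} 1/k \le 2\log n$, we get
\[
\Delta \le 4C_1\log^2 n \cdot \big(\beta\E[B(Y_{\bg})] + \beta^2\Delta\big) \le \frac{\E[B(Y_{\bg})]}{2\beta} + \frac{\Delta}{2}.
\]
Therefore $\dtv(Y_{\bs},Y_{\bg}) \le \Delta \le \E[B(Y_{\bg})]/\beta$. \qed

\begin{thebibliography}{99}

\bibitem{AM15} A.~El Alaoui and M.~W. Mahoney. Fast randomized kernel ridge regression with statistical guarantees. In \emph{NIPS}, 2015.

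\bibitem{BO10} E.~Blais and R.~O'Donnell. Lower bounds for testing function isomorphism. In \emph{CCC}, 2010.

\bibitem{CG18} C.~L. Canonne and T.~Gur. An adaptivity hierarchy theorem for property testing. \emph{Computational Complexity}, 27, 2018. arXiv:1702.05678.

\bibitem{CDST15} X.~Chen, A.~De, R.~A. Servedio, and L.-Y. Tan. Boolean function monotonicity testing requires (almost) $n^{1/2}$ non-adaptive queries. In \emph{STOC}, 2015. arXiv:1412.5657.

\bibitem{CST14} X.~Chen, R.~A. Servedio, and L.-Y. Tan. New algorithms and lower bounds for monotonicity testing. In \emph{FOCS}, 2014.

\bibitem{CSTW17} X.~Chen, R.~A. Servedio, L.-Y. Tan, and E.~Waingarten. Adaptivity is exponentially powerful for testing monotonicity of halfspaces. In \emph{RANDOM}, 2017. arXiv:1706.05556.

\bibitem{CCKK26} V.~Chernozhukov, D.~Chetverikov, K.~Kato, and Y.~Koike. Sharp high-dimensional Gaussian approximations over rectangles without covariance restrictions. arXiv:2611.21474, 2026.

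\bibitem{DZ20} H.~Deng and C.-H. Zhang. Beyond Gaussian approximation: Bootstrap for maxima of sums of independent random vectors. \emph{Annals of Statistics}, 48(6), 2020.

\bibitem{Eld13} R.~Eldan. Thin shell implies spectral gap up to polylog via a stochastic localization scheme. \emph{Geometric and Functional Analysis}, 23(2), 2013.

\bibitem{GGR98} O.~Goldreich, S.~Goldwasser, and D.~Ron. Property testing and its connection to learning and approximation. \emph{Journal of the ACM}, 45(4), 1998.

\bibitem{GOWZ10} P.~Gopalan, R.~O'Donnell, Y.~Wu, and D.~Zuckerman. Fooling functions of halfspaces under product distributions. In \emph{CCC}, 2010.

\bibitem{MORS09} K.~Matulef, R.~O'Donnell, R.~Rubinfeld, and R.~A. Servedio. Testing $\pm1$-weight halfspaces. In \emph{RANDOM}, pages 646--657, 2009.

\bibitem{MORS10} K.~Matulef, R.~O'Donnell, R.~Rubinfeld, and R.~A. Servedio. Testing halfspaces. \emph{SIAM Journal on Computing}, 39(5):2004--2047, 2010.

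\bibitem{McD89} C.~McDiarmid. On the method of bounded differences. In \emph{Surveys in Combinatorics}. Cambridge University Press, 1989.

\bibitem{OD14} R.~O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

\bibitem{Pet75} V.~V. Petrov. \emph{Sums of Independent Random Variables}. Springer, 1975.

\bibitem{PW13} E.~Price and D.~P. Woodruff. Lower bounds for adaptive sparse recovery. In \emph{SODA}, 2013.

\bibitem{RS15} D.~Ron and R.~A. Servedio. Exponentially improved algorithms and lower bounds for testing signed majorities. \emph{Algorithmica}, 72(2):400--429, 2015.

\bibitem{RS96} R.~Rubinfeld and M.~Sudan. Robust characterizations of polynomials with applications to program testing. \emph{SIAM Journal on Computing}, 25(2), 1996.

\end{thebibliography}

\end{document}
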